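\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
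\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Cohomology of local systems on $\CM_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We calculate, in each degree, the cohomology of all symplectic local systems
on the moduli space $\CM_2$ of curves of genus $2$. The main step is a proof
of Petersen's conjecture on the Gysin map from the locus of products of
elliptic curves. We determine the kernel of this map at every level.
\end{abstract}

\maketitle

\section{Introduction}

Let $\VV$ be the rank $4$ local system on $\CM_2$ whose fibre at a curve is
its first rational cohomology. For $a\ge b\ge0$, let $\VV_{a,b}$ be the
variation of Hodge structure of weight $a+b$ associated to the irreducible
representation of $\SP(4)$ with highest weight $(a,b)$. Getzler \cite{Getzler}
found the Euler characteristics of these local systems, in the form of the
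series
$$
f_2(u,v)=\sum_{k,\ell}u^kv^\ell\,
e\bigl(\CM_2,S^k\VV\otimes S^\ell{\textstyle\bigwedge^2}\VV\bigr).
$$
Gorsky \cite{Gorsky} has since solved the equivalent problem for the spaces
$\CM_{g,n}$ in all genera. In genus $2$, the Euler characteristics are also
known as virtual Hodge structures and Galois representations, by a formula
conjectured by Faber and van der Geer \cite{FvdG} and proved in general by
Petersen \cite{PA2}. Here we determine the individual cohomology groups.

They vanish if $a+b$ is odd, and also above degree $3$, because the coarse
space of $\CM_2$ is affine. The only non-zero group in degree $0$ is
$H^0(\CM_2,\Q)$, and the only one in degree $1$ is
$H^1(\CM_2,\VV_{2,2})\cong\Q(-3)$ \cite{Pct,Watanabe}. The problem is thus to
separate $H^2$ from $H^3$. Let $s_k$ be the dimension of the space of cusp
forms of weight $k$ for $\SL(2,\Z)$, and let $\sS[k]$ be the associated Hodge
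structure, of weight $k-1$ and dimension $2s_k$.

\begin{theorem}\label{main}
There are isomorphisms of rational Hodge structures
$$
H^2(\CM_2,\VV_{a,b})\cong
\begin{cases}
\sS[12](-1), & (a,b)=(10,0),\\
\Q(-a-2), & a>b>0\text{ and }a+b\in\{4,6,10\},\\
\Q(-a-1)^{\oplus(s_{2a+4}-1)}, & a=b\ge4\text{ even},\\
0, & \text{otherwise.}
\end{cases}
$$
\end{theorem}

The resulting formula for $H^3$, up to semisimplification, is
Corollary~\ref{H3}.

The complement of $\CM_2$ in the moduli space $\CA_2$ of principally polarized
abelian surfaces is the smooth divisor $\cD$ of products of elliptic curves.
Write $[N]$ for full level $N$ structure. As in \cite{PT,Pct,Watanabe}, we
use the Gysin sequence
\begin{equation}\label{gysin}
H^2(\CA_2[N],\VV_{a,b})\to H^2(\CM_2[N],\VV_{a,b})\to
H^1(\cD[N],\VV_{a,b})(-1)\xrightarrow{\gamma}H^3(\CA_2[N],\VV_{a,b}).
\end{equation}
Denote the kernel of $\gamma$ by $K_{a,b}(N)$. For $N=1$, Petersen conjectured
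that $\gamma$ is injective whenever $s_{a+b+4}>0$. The conjecture is recorded
in Section~7 of Watanabe \cite{Watanabe}, who proved it for the Eisenstein
class and left the cuspidal classes open. Theorem~\ref{main} contains the
conjecture, and also settles the cases in which $s_{a+b+4}=0$. (The case $a=b$
of the theorem is due to Petersen \cite{Pct}.) Our method applies at all
levels.

\begin{theorem}\label{level}
Let $N\ge1$.
\begin{enumerate}
\item If $a+b>10$, then $K_{a,b}(N)=0$.
\item If $b>0$, then $K_{a,b}(N)$ is a sum of copies of $\Q(-a-2)$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{main}, the bound $10$ is sharp, and (2) fails for $b=0$. If
$a>b>0$, then $H^2(\CA_2[N],\VV_{a,b})=0$ \cite{LS}, so that $K_{a,b}(N)$ is
the whole of $H^2(\CM_2[N],\VV_{a,b})$. For $a+b\le10$ and $N>1$, we do not
have a closed formula for $K_{a,b}(N)$, but Theorem~\ref{exact} describes it by
explicit linear conditions in the regular representation of $\SP(4,\Z/N)$. For
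example, we find that $H^1(X_0(11))(-1)$ is a subquotient of
$H^2(\CM_2[11],\Q)$.

The idea is easiest to see at level $1$. A cusp form $f$ of weight $a-b+2$ in
the kernel of $\gamma$ is the residue along $\cD$ of a meromorphic
vector-valued Siegel modular form. We evaluate one component of this form in
two ways, at the place where $\cD$ meets the boundary. The residue theorem on
an elliptic curve gives $f/(b+1)$, while the absence of modular forms of weight
$2$ gives $(a+2)f/12$. If $f\ne0$, it follows that
$$
(a+2)(b+1)=12.
$$
Since $f$ has weight at least $12$, this forces $(a,b)=(10,0)$.

Sections 2 and 3 carry out this argument, and Section 4 treats forms which are
not cuspidal. We calculate the cohomology of $\CM_2$ in Section 5, and return
to higher level in Section 6.

All moduli spaces are regarded as stacks over $\C$. We use the mixed Hodge
structures of Saito \cite{Saito}, whose Hodge filtrations are computed by
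logarithmic de Rham complexes. Throughout Sections 2--6, except in
Corollary~\ref{series}, we put
$$
p=a+2,\qquad q=b,\qquad j=p+q,\qquad k=p-q .
$$

\section{The Gysin map and meromorphic modular forms}

Fix $N\ge3$. Let $\rho$ be the unitary representation of $G=\SP(4,\Z)$ on the
space $W$ of functions on $\SP(4,\Z/N)$. For a subgroup $H$ of $G$, let $\Pi_H$
be the orthogonal projection onto $W^H$. We identify sections and cohomology
classes on $\CA_2[N]$ with $G$-equivariant ones on the Siegel half-space, with
coefficients in $W$. Those of level $M\mid N$ have coefficients in the space of
functions on $\SP(4,\Z/M)$. In particular $K_{a,b}(M)\subset K_{a,b}(N)$, so
the assumption $N\ge3$ is harmless.

Write
$Z=\bigl(\begin{smallmatrix}\tau_1&z\\z&\tau_2\end{smallmatrix}\bigr)$, let
$x,y$ be the standard frame of the Hodge bundle $\EE$, and let
$$
\CE=S^j\EE\otimes(\det\EE)^{1-q}.
$$
A section of $\CE$ is a binary form $\Phi=\sum_i\Phi_i(Z)x^{j-i}y^i$, with
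$W$-valued coefficients, such that
\begin{equation}\label{modular}
\Phi(gZ;x,y)=\det J(g,Z)^{1-q}\,\rho(g)\,\Phi\bigl(Z;(x,y)J(g,Z)\bigr),
\qquad g\in G,
\end{equation}
where $J(g,Z)$ is the usual $\GL(2)$-valued factor of automorphy.

Let $\st,\sn\in G$ be the translations by $1$ in $\tau_2$ and in $z$. Embed
$\GL(2,\Z)$ in $G$ by $A\mapsto\operatorname{diag}(A,{}^tA^{-1})$, and let $\su$
and $\sw$ be the images of
$\bigl(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\bigr)$ and
$\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. For these
elements, \eqref{modular} reads
\begin{align}
\Phi(\tau_1,z+1,\tau_2;x,y)&=\rho(\sn)\,\Phi(Z;x,y),\label{n}\\
\Phi(\tau_1,z+\tau_1,\tau_2+2z+\tau_1;x,y)&=\rho(\su)\,\Phi(Z;x,y-x),
\label{u}\\
\Phi(\tau_2,z,\tau_1;x,y)&=(-1)^{q+1}\rho(\sw)\,\Phi(Z;y,x).\label{w}
\end{align}
The stabilizer of the diagonal $z=0$ is
$(G_1\times G_2)\rtimes\langle\sw\rangle$, where $G_i\cong\SL(2,\Z)$ acts on
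$\tau_i$. If $g\in G_2$ has bottom row $(\mu,\nu)$, and $J=\mu\tau_2+\nu$, then
\begin{equation}\label{g}
\Phi(\tau_1-\mu z^2/J,\,z/J,\,g\tau_2;x,y)
=J^{1-q}\rho(g)\,\Phi(Z;x+\mu zy,Jy).
\end{equation}

The Heisenberg group $U=\langle\st,\sn,\su\rangle$ is normalized by $G_1$,
which acts in the standard way on $U/\langle\st\rangle\cong\Z^2$. Hence the
operator
$$
\Lambda=\Pi_{G_2}\Pi_U:W^{G_2}\to W^{G_2}
$$
commutes with $G_1$. It is self-adjoint, and its eigenvalues lie in $[0,1]$.

Let $X$ be the Igusa compactification of $\CA_2[N]$, let $\Delta$ be its
boundary, and let $D$ be the closure of $\cD[N]$. We recall their structure
\cite{Igusa,Yamazaki}. The variety $X$ is smooth, $\Delta+D$ has normal
crossings, and $D$ is a disjoint union of products of two modular curves
$X(N)$. The group $G$ is transitive on the components of $\Delta$, on its
double curves, and on its triple points. The component $\Delta_0$ at
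$\tau_2=i\infty$ is the elliptic modular surface over $X(N)$, with coordinates
$(\tau_1,z)$. It meets $D$ in the sections $z\in\Z+\Z\tau_1$, and it meets the
other components of $\Delta$ in its singular fibres, which are $N$-gons. The
bundle $\EE$ extends to $X$, and $x,y$ is a frame on the toric charts at
infinity.

\subsection*{The source of the Gysin map}
The restriction of $\VV_{a,b}$ to $\SL(2)\times\SL(2)$ is the sum of the
representations $S^m\boxtimes S^n$, twisted to have weight $a+b$, for which
\begin{equation}\label{branch}
m+n\equiv a+b\pmod 2,\qquad |m-n|\le a-b\le m+n\le a+b .
\end{equation}
On a summand with $m=n$, the element $\sw$ acts as $(-1)^b$ times the
transposition; see \cite[Proposition 3.4]{Pd}. The only summand with $n=0$ is
$S^{a-b}(-b)$. Along $z=0$, the last step of its Hodge filtration is spanned by
the Cartan product $x^{a-b}\vartheta^b$, where $\vartheta\in\VV_{1,1}$ is the
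difference of the polarizations of the two elliptic curves. The K\"unneth
formula now gives
\begin{equation}\label{source}
H^1(\cD[N],\VV_{a,b})(-1)\otimes\C\cong
H^1\bigl(G_1,S^{k-2}\otimes W^{G_2}\bigr)(-b-1).
\end{equation}

By Eichler--Shimura theory \cite{Zucker}, the Hodge types of \eqref{source}
are $(p,q+1)$, $(q+1,p)$ and $(p,p)$. Its subspace $F^p$ is the space
$M_k(W^{G_2})$ of modular forms of weight $k$ for $G_1$ with values in
$W^{G_2}$, and the cusp forms are the classes of type $(p,q+1)$ in the part of
lowest weight. The class of $f$ is represented by the sum $\omega_f$ of
$f(\tau_1)x^{a-b}\vartheta^b\,d\tau_1$ and its image under $\sw$. Since
$K_{a,b}(N)$ is a rational mixed Hodge substructure, it vanishes if and only if
$F^pK_{a,b}(N)$ does.

\subsection*{The target of the Gysin map}
Let $\CV_{a,b}$ be the canonical extension of $\VV_{a,b}\otimes\CO$ to $X$.
The $p$th graded piece of its logarithmic de Rham complex has terms
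$$
\CG^i=\Omega^i_X(\log\Delta)\otimes\gr_F^{p-i}\CV_{a,b}.
$$
Since $\Omega^1_X(\log\Delta)\cong S^2\EE$ and
$\gr_F\CV_{1,0}\cong\EE\oplus\EE^\vee$, this is the complex of bundles
associated to $\EE$ by a complex of representations of $\GL(2)$. By Faltings
and Chai \cite[Chapter VI, \S5, Theorem 5.5]{FC}, it is the direct sum of
$\CE[-2]$ and an acyclic complex, and
\begin{equation}\label{FC}
\gr_F^pH^3(\CA_2[N],\VV_{a,b})\cong H^1(X,\CE),\qquad
\gr_F^pH^3_c(\CA_2[N],\VV_{a,b})\cong H^1(X,\CE(-\Delta)).
\end{equation}

For $f\in M_k(W^{G_2})$, define a polar part along $D$, that is, a section of
$\CE(D)|_D$, by
$$
R_f=\frac{f(\tau_1)\,x^py^q+(-1)^{q+1}\rho(\sw)f(\tau_2)\,x^qy^p}{2\pi iz}.
$$

\begin{proposition}\label{polar}
The class of $\gamma(\omega_f)$ in $H^1(X,\CE)$ is a non-zero constant times
the coboundary of $R_f$. In particular, if $\gamma(\omega_f)=0$, there is a
section $\Phi\in H^0(X,\CE(D))$ with polar part $R_f$.
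\end{proposition}

\begin{proof}
Define $\widetilde\CG$ in the same way as $\CG$, with logarithmic poles along
$\Delta+D$. Then $\gr_F^p\gamma$ is the connecting map of the residue sequence
$0\to\CG\to\widetilde\CG\to\widetilde\CG/\CG\to0$. The differentials are
$\CO_X$-linear, and $\widetilde\CG\subset\CG(D)$. The projection
$\varpi:\CG\to\CE[-2]$ therefore maps the residue sequence to the shift of
$0\to\CE\to\CE(D)\to\CE(D)|_D\to0$. It remains to calculate
$\varpi(dz/z\wedge\omega_f)$.

The bundle $\CE$ occurs once in $\CG^2$, as the Cartan product of
$\Omega^2_X(\log\Delta)\cong S^2\EE\otimes\det\EE$ and the summand
$S^{a+b}\EE\otimes(\det\EE)^{-b}$ of $\gr_F^a\CV_{a,b}$. Up to a scalar,
$\varpi$ is thus given by multiplication of binary forms. The differentials
$d\tau_1$, $dz$, $d\tau_2$ correspond to $x^2$, $xy$, $y^2$, so
$dz\wedge d\tau_1$ corresponds to a non-zero multiple of $x^2$.

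To project to the second factor, regard $\VV_{a,b}$ as a quotient of
$S^{a-b}\VV_{1,0}\otimes S^b\VV_{1,1}$, project to
$$
\gr_F^1\CV_{1,0}=\EE\qquad\text{and}\qquad
\gr_F^1\CV_{1,1}=S^2\EE\otimes(\det\EE)^{-1},
$$
and multiply. This map kills the other irreducible constituents of the tensor
product, because none of them has the weight $(a,-b)$. The vector $\vartheta$
has weight zero for the diagonal torus, so it goes to a non-zero multiple of
$xy$. Hence $\varpi$ takes $x^{a-b}\vartheta^b\,dz\wedge d\tau_1$ to a non-zero
multiple of $x^2x^{a-b}(xy)^b=x^py^q$. This gives the first term of $R_f$, and
the second follows from \eqref{w}.
\end{proof}

\section{The expansion along the diagonal}

In this section, $f\in M_k(W^{G_2})$ is a cusp form. The polar part $R_f$ has
no term in $y^{q+1}$, and we study this component of $\Phi$.

\begin{lemma}\label{elliptic}
If $\phi$ is a section of $\CE(D)|_\Delta$ with polar part $R_f$, then on
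$\Delta_0$,
$$
\phi_{q+1}(\tau_1,z)=\frac{\Pi_Uf(\tau_1)}{q+1}.
$$
\end{lemma}

\begin{proof}
Fix $\tau_1$. The values of $\phi$ are fixed by $\st$, and its polar part at
$z=0$ is $fx^py^q/2\pi iz$. By \eqref{n} and \eqref{u}, its polar part at any
lattice point has degree at most $q$ in $y$. Hence $\phi_i$ is entire for
$i>q$.

Suppose that $n>q$, and that $\phi_i=0$ for all $i>n$. Then $\|\phi_n\|$ is
doubly periodic, so $\phi_n$ is constant, and therefore fixed by $U$. The
function $\chi=\Pi_U\phi_{n-1}$ satisfies
$$
\chi(z+1)=\chi(z),\qquad\chi(z+\tau_1)=\chi(z)-n\phi_n .
$$
Integration around a period parallelogram gives
$n\phi_n=2\pi i\Res_{z=0}\chi$. This vanishes if $n>q+1$, and equals $\Pi_Uf$
if $n=q+1$. The lemma follows by descending induction from $n=j$.
\end{proof}

Expansion in $z$ is a standard way to obtain elliptic modular forms from
Jacobi forms and Siegel modular forms \cite{EZ,CFG}. In our case, the pole
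produces a correction by the Eisenstein series
$E_2(\tau)=1-24e^{2\pi i\tau}-\cdots$. We allow $\Phi$ to be $C^\infty$, since
this will be needed in Section~6.

\begin{lemma}\label{diagonal}
Let $\Phi$ be a $C^\infty$ section of $\CE$ on $\CM_2[N]$ such that $\Phi-R_f$
extends smoothly across $z=0$. Then
$$
\Psi(\tau_1,\tau_2)=\Pi_{G_2}\Phi_{q+1}(\tau_1,0,\tau_2)
-\frac p{12}E_2(\tau_2)f(\tau_1)
$$
transforms with weight $2$ under $\SL(2,\Z)$ in the variable $\tau_2$.
\end{lemma}

\begin{proof}
The coefficient of $x^{p-1}y^{q+1}$ in \eqref{g} is
$$
\Phi_{q+1}(gZ)=\rho(g)\sum_{i\le q+1}\binom{j-i}{q+1-i}
(\mu z)^{q+1-i}J^{1-q+i}\,\Phi_i(Z).
$$
As $z\to0$, only the terms $i=q+1$ and $i=q$ survive. Since $\rho(g)f=f$, we
obtain
$$
\Phi_{q+1}(\tau_1,0,g\tau_2)=J^2\rho(g)\Phi_{q+1}(\tau_1,0,\tau_2)
+\frac{p\,\mu J}{2\pi i}f(\tau_1).
$$
Now apply $\Pi_{G_2}$, and use $E_2(g\tau_2)=J^2E_2(\tau_2)+12\mu J/2\pi i$.
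\end{proof}

\begin{proposition}\label{cusp}
If $f$ is a cusp form and $\gamma(\omega_f)=0$, then
$\Lambda f=\frac{p(q+1)}{12}f$.
\end{proposition}

\begin{proof}
Take $\Phi$ as in Proposition~\ref{polar}. The function $\Psi$ is holomorphic
in $\tau_2$, including at $i\infty$, and by Lemma~\ref{elliptic},
\begin{equation}\label{limit}
\Psi(\tau_1,i\infty)=\frac{\Lambda f(\tau_1)}{q+1}-\frac p{12}f(\tau_1).
\end{equation}
There are no non-zero modular forms of weight $2$ for $\SL(2,\Z)$, so $\Psi=0$
by Lemma~\ref{diagonal}.
\end{proof}

\section{The constant term}

The Eisenstein classes are detected at the zero-dimensional cusp. This idea is
due to Petersen \cite{Pct}, and was applied to $\gamma$ by Watanabe
\cite{Watanabe}; their arguments use periods of cusp forms. We use instead an
estimate which is uniform in the level.

The double curve $\tau_1=\tau_2=i\infty$ of $\Delta$ is a projective line with
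coordinate $e^{2\pi iz/N}$, which meets $D$ at the points $z\in\Z/N$. Its ends
are the triple points
$$
o_\pm=\lim_{t\to\infty}
it\bigl(\begin{smallmatrix}2&\pm1\\ \pm1&2\end{smallmatrix}\bigr),
$$
and $\su o_-=o_+$. Let $H\subset G$ be the stabilizer of $o_-$. Modulo $N$, it
is generated by the translations and the twelve automorphisms in $\GL(2,\Z)$ of
the form $\bigl(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\bigr)$, among
which is $\sw$. It acts on $W$-valued binary forms of degree $j$ by the
right-hand side of \eqref{modular}. For $f\in M_k(W^{G_2})$, put
$$
c=\Pi_{\langle\sn\rangle}f(i\infty),\qquad c'=(-1)^{q+1}\rho(\sw)c .
$$

\begin{lemma}\label{corner}
If $f$ is not a cusp form, then $\|c\|=\|c'\|\ne0$. If $\gamma(\omega_f)=0$,
there is an $H$-invariant binary form $P=\sum_iP_ix^{j-i}y^i$ such that
\begin{equation}\label{difference}
P(x,y)-\rho(\su)P(x,y-x)=c\,x^py^q+c'\,x^qy^p .
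\end{equation}
\end{lemma}

\begin{proof}
The vector $v=\rho(\sw)f(i\infty)$ is fixed by $G_1$ and by $\st$. Decompose it
into eigenvectors for $U/\langle\st\rangle\cong\Z^2$. The set of characters
which occur is stable under $G_1$. A character of $\Z^2$ of finite order is
trivial on some primitive vector, so it is conjugate under $G_1$ to one which
is trivial on $\sn$. Thus $v\ne0$ implies that
$c'=\pm\Pi_{\langle\sn\rangle}v\ne0$.

For the second assertion, take $\Phi$ as in Proposition~\ref{polar}, and let
$P=\Phi(o_-)$. By \eqref{u}, we have $\Phi(o_+)=\rho(\su)P(x,y-x)$. The residue
theorem for $\Phi\,dz$ on the double curve gives
$$
N\bigl(\Phi(o_-)-\Phi(o_+)\bigr)
=2\pi i\sum_{m\in\Z/N}\rho(\sn)^m\Res_{z=0}\Phi
=N(c\,x^py^q+c'\,x^qy^p).\qedhere
$$
\end{proof}

To solve \eqref{difference}, define $h_s(\xi)$ for $|\xi|=1$ by
$$
\frac1{1-\xi e^{-t}}=\sum_sh_s(\xi)\,t^s ,
$$
so that $h_s(\xi)=0$ for $s<-1$. Write $h_s$ for the normal operator
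$h_s(\rho(\su))$. Setting $x=1$, the left-hand side of \eqref{difference} is
$(1-\rho(\su)e^{-\partial})P$, where $\partial=d/dy$. Applying
$\sum_sh_s\partial^{s+1}$ to both sides, we find that
\begin{equation}\label{solution}
i!\,P_i=p!\,h_{p-i}\,c'+q!\,h_{q-i}\,c,\qquad 1\le i\le j .
\end{equation}

\begin{lemma}\label{estimate}
If $s>0$ is odd, $h_s$ is invertible. For $l>0$, we have
$$
\|h_3h_{3+l}^{-1}\|\le42^{l/2}\quad(l\text{ even}),\qquad
\|h_2h_{2+l}^{-1}\|\le\sqrt3\cdot12^{(l-1)/2}\quad(l\text{ odd}).
$$
\end{lemma}

\begin{proof}
It suffices to consider one eigenvalue $\xi=e^{i\theta}$. For odd $s>0$, the
partial fraction expansion gives
$|h_s(\xi)|=\sum_n(\theta+2\pi n)^{-s-1}$, where $n$ runs over the integers
with $\theta+2\pi n\ne0$. This is positive, and by the Cauchy--Schwarz
inequality, $|h_s/h_{s+2}|$ does not increase with $s$.

If $\xi=1$, then $h_s=B_{s+1}/(s+1)!$ for $s>0$, where the $B_n$ are the
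Bernoulli numbers. Hence $h_2=0$ and $|h_3/h_5|=42$. If $\xi\ne1$ and
$T=\cot(\theta/2)$, then $|h_2/h_1|=|T|/2$ and $|h_3/h_1|=(1+3T^2)/12$. Hence
$|h_1/h_3|\le12$ and $|h_2/h_3|\le\sqrt3$.
\end{proof}

\begin{proposition}\label{eisenstein}
If $a+b>10$ and $\gamma(\omega_f)=0$, then $f$ is a cusp form.
\end{proposition}

\begin{proof}
Suppose not, and take $P$ as in Lemma~\ref{corner}. Since $P$ is fixed by
$\sw$, we have $\|P_i\|=\|P_{j-i}\|$. Note that $j\ge13$. Let $r=3$ if $j$ is
even, and $r=2$ if $j$ is odd.

Suppose first that $q>r$, and put $l=k$ and $M=p!/q!$. By \eqref{solution},
$P_{p+r}=0$. Hence $P_{q-r}=0$, which says that
$$
h_r\,c=-M\,h_{r+l}\,c' .
$$
Suppose next that $q\le r$, and put $l=k-2r\ge j-4r\ge2$ and
$M=(p-r)!/(q+r)!$. The second term of \eqref{solution} vanishes for $i=q+r$ and
for $i=p-r$, so the equality $\|P_{p-r}\|=\|P_{q+r}\|$ says that
$$
\|h_r\,c'\|=M\,\|h_{r+l}\,c'\| .
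$$

In both cases $r+l$ is odd, and $\|c\|=\|c'\|\ne0$ implies that
$\|h_rh_{r+l}^{-1}\|\ge M$. In both cases $M$ is the product of $l$ consecutive
integers, all greater than $r$, which are placed symmetrically about $(j+1)/2$.
Group these integers in pairs with sum $j+1$. If $j$ is even, each pair has
product at least $4\cdot11$, so that $M\ge44^{l/2}$. If $j$ is odd, each pair
has product at least $3\cdot11$, so that $M\ge7\cdot33^{(l-1)/2}$. Either bound
contradicts Lemma~\ref{estimate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}\,(1)]
Let $a+b>10$ and $f\in F^pK_{a,b}(N)$. By Proposition~\ref{eisenstein}, $f$ is
a cusp form. Since $p(q+1)\ge p+q>12$ and $\|\Lambda\|\le1$,
Proposition~\ref{cusp} shows that $f=0$.
\end{proof}

\section{The calculation of $H^*(\CM_2,\VV_{a,b})$}

In this section the level is $1$ and $a+b$ is even. We exclude $(a,b)=(0,0)$,
for which the cohomology is that of a point. Brackets denote classes in the
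Grothendieck ring of real mixed Hodge structures, and $\sL$ is the class of the
Tate structure of weight $2$. Let $\overline\sS[a-b,b+3]$ be the part of weight
$a+b+3$ of the Hodge structure attached to Siegel cusp forms of type
$S^{a-b}\otimes\det^{b+3}$.

We use Petersen's theorem \cite[Theorem 2.1]{PA2} in its Poincar\'e dual form.
(For the restriction to real coefficients, see \cite[\S4.3.1]{CKP}.) It states
that $H^2(\CA_2,\VV_{a,b})$ vanishes unless $a=b$ is even, in which case it is
$\Q(-a-1)^{\oplus s_{2a+4}}$, and that
\begin{align}
[H^3(\CA_2,\VV_{a,b})]&=\overline\sS[a-b,b+3]
+\sL^{b+1}\bigl(s_{a+b+4}\sS[a-b+2]+\sS[a+3]\bigr)\label{A3}\\
&\qquad+(\alpha+\sigma)\sL^{a+2}+\varepsilon\sL^{a+b+3},\notag\\
[H^4(\CA_2,\VV_{a,b})]&=\sL^{a+2}\bigl(\sS[b+2]+\sigma\bigr)
+\beta\sL^{a+b+3}.\label{A4}
\end{align}
Here
$$
\alpha=\begin{cases}0,&a=b\text{ even},\\ s_{a+4}+1,&b=0,\\
s_{a+b+4},&\text{otherwise},\end{cases}\qquad
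\beta=\begin{cases}s_{a-b+2}+1,&a>b>0\text{ both even},\\
s_{a-b+2},&\text{otherwise},\end{cases}
$$
and $\varepsilon$ is $1$ if $a=b$ is odd and $0$ otherwise. The integer
$\sigma$ is zero unless $a=b$ is even, when it is the number of eigenforms of
weight $2a+4$ with vanishing central $L$-value. It will cancel from our
formula.

\begin{proof}[Proof of Theorem \ref{main}]
If $a=b$, the group \eqref{source} vanishes, so $H^2(\CM_2,\VV_{a,a})$ is the
cokernel of
$$
H^0(\cD,\VV_{a,a})(-1)\to H^2(\CA_2,\VV_{a,a}).
$$
The target is zero unless $a\ge4$ is even, and then the map has rank $1$
\cite[Theorem 5.1]{Pct}.

Let $a>b$, so that $H^2(\CM_2,\VV_{a,b})=K_{a,b}(1)$ and $k\ge4$. Let $f$ be a
non-zero element of $F^pK_{a,b}(1)$. Applying $\Pi_G$, we may take $\rho$ to be
trivial in Sections 3 and 4. If $f$ is a cusp form, then $k\ge12$, and
Proposition~\ref{cusp} gives $p(q+1)=12$. Hence $(a,b)=(10,0)$.

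If $f$ is not a cusp form, then $a+b\le10$ by Proposition~\ref{eisenstein}. By
\eqref{solution},
$$
(q+1)!\,P_{q+1}=p!\,\frac{B_k}{k!}\,c'+q!\,c,\qquad P_{p-1}=\frac p{12}\,c' .
$$
Since $P_{q+1}=(-1)^{q+1}P_{p-1}$ and $c'=(-1)^{q+1}c\ne0$, it follows that
\begin{equation}\label{bernoulli}
\frac{p(q+1)}{12}-1=(-1)^{q+1}\binom pqB_k .
\end{equation}
This equation fails when $b=0$ and when $a+b=8$:
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|c|c|c|c|c|}\hline
(a,b)&(2,0)&(4,0)&(6,0)&(8,0)&(10,0)&(7,1)&(6,2)&(5,3)\\ \hline
\text{left side}&-\frac23&-\frac12&-\frac13&-\frac16&0&\frac12&1&\frac43\\
\hline
\text{right side}&\frac1{30}&-\frac1{42}&\frac1{30}&-\frac5{66}&
\frac{691}{2730}&-\frac3{10}&-\frac23&-\frac76\\ \hline
\end{array}
$$
There remain the seven pairs with $a>b>0$ and $a+b\in\{4,6,10\}$.

For these seven pairs, the source of $\gamma$ is $\Q(-a-2)$. Since
$s_8=s_{10}=s_{14}=0$, all weights in \eqref{A3} are odd, and so $\gamma=0$.
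For $(a,b)=(10,0)$, we have shown that $K_{10,0}(1)\subset\sS[12](-1)$. There
are no Siegel cusp forms of type $S^{10}\otimes\det^3$ \cite[\S2.1]{PA2}, so
\eqref{A3} equals $\sL^{12}$. Hence $\gamma$ vanishes on $\sS[12](-1)$.
\end{proof}

As a check, \eqref{bernoulli} does hold for each of the seven pairs.

For even $m\ge2$, let $\sH_m=\sS[m+2]+\sL^{m+1}$ be the class of
$H^1(\SL(2,\Z),S^m)$, and let $\sH_0=0$. Let $\sT_{m,n}=\sH_m\sH_n$ for $m>n$,
and let $\sT_{m,m}$ be $\bigwedge^2\sH_m$ if $b$ is even and $S^2\sH_m$ if $b$
is odd.

\begin{corollary}\label{H3}
We have
\begin{align*}
[H^3(\CM_2,\VV_{a,b})]&=\overline\sS[a-b,b+3]
+\sL^{b+1}\bigl(s_{a+b+4}\sS[a-b+2]+\sS[a+3]-\sH_{a-b}\bigr)\\
&\qquad+\sL^{a+2}\bigl(\alpha-\sS[b+2]\bigr)+(\varepsilon-\beta)\sL^{a+b+3}\\
&\qquad+[K_{a,b}(1)]+\sum_{m,n}\sL^{1+(a+b-m-n)/2}\,\sT_{m,n},
\end{align*}
where the sum is over the even $m\ge n\ge2$ which satisfy \eqref{branch}. Here
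$K_{a,b}(1)$ is the group in Theorem~\ref{main} if $a>b$, and is zero if $a=b$.
\end{corollary}

\begin{proof}
With coefficients in $\VV_{a,b}$, the Gysin sequence ends in
$$
0\to K_{a,b}(1)\to H^1(\cD)(-1)\to H^3(\CA_2)\to H^3(\CM_2)\to
H^2(\cD)(-1)\to H^4(\CA_2)\to0 .
$$
By \eqref{branch} and the K\"unneth formula, the class of $H^1(\cD)(-1)$ is
$\sL^{b+1}\sH_{a-b}$, and that of $H^2(\cD)(-1)$ is the sum over $m,n$. Now
substitute \eqref{A3} and \eqref{A4}.
\end{proof}

The Gysin sequence and Petersen's theorem are valid in $\ell$-adic cohomology,
so Theorem~\ref{main} and Corollary~\ref{H3} also hold for Galois
representations, up to semisimplification. Here are some examples.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|c|c|c|c|c|c|c|}\hline
(a,b)&(2,0)&(1,1)&(4,0)&(3,1)&(2,2)&(6,0)&(5,1)&(4,2)&(3,3)&(10,0)\\ \hline
H^1&0&0&0&0&\sL^3&0&0&0&0&0\\ \hline
H^2&0&0&0&\sL^5&0&0&\sL^7&\sL^6&0&\sL\,\sS[12]\\ \hline
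H^3&0&\sL^5&0&\sL^7&0&\sL^9&\sL^8+\sL^9&0&\sL^8+\sL^9&\sL^{13}\\ \hline
\end{array}
$$
These reproduce the Euler characteristics listed in the last section of
\cite{Getzler}. In particular, the positive value $e(\CM_2,S^{10}\VV)=1$ noted
there is explained by the cusp form of weight $12$.

\subsection*{The Poincar\'e series}
We can now split $f_2(u,v)$ according to degree. Put
$$
m_{a,b}=\frac{(u^{a-b}+u^{a-b+2}+\dots+u^{a+b})(v^b+v^{b+1}+\dots+v^a)}
{(1-v)(1-v^2)},\qquad g(t)=\frac{t^{10}}{(1-t^2)(1-t^6)} .
$$

\begin{corollary}\label{series}
The series $\mathsf b_i=\sum_{k,\ell}u^kv^\ell\dim
H^i(\CM_2,S^k\VV\otimes S^\ell\bigwedge^2\VV)$ are given by
$\mathsf b_0=m_{0,0}$, $\mathsf b_1=m_{2,2}$,
$$
\mathsf b_2=2m_{10,0}+m_{3,1}+m_{5,1}+m_{4,2}+m_{9,1}+m_{8,2}+m_{7,3}+m_{6,4}
+\frac{g(v)-u^2g(u^2v)}{(1-u^2)(1-v)(1-v^2)},
$$
and $\mathsf b_3=\mathsf b_0-\mathsf b_1+\mathsf b_2-f_2(u,v)$.
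\end{corollary}

\begin{proof}
Ignoring Tate twists,
$(1-v)(1-v^2)\sum_\ell v^\ell S^\ell\bigwedge^2\VV=\sum_nv^n\VV_{n,n}$. By the
symplectic Pieri rule, $S^k\VV\otimes\VV_{n,n}$ is the sum of those $\VV_{a,b}$
for which $b\le n\le a$ and $k\in\{a-b,a-b+2,\dots,a+b\}$. Thus $m_{a,b}$ is
the generating function for the multiplicity of $\VV_{a,b}$. For even $a\ge4$,
the number $s_{2a+4}-1=\lfloor(a-4)/6\rfloor$ is the coefficient of $t^a$ in
$g(t)$. Now apply Theorem~\ref{main}.
\end{proof}

\section{The kernel of the Gysin map at level $N$}

The necessary conditions of Sections 3 and 4 are also sufficient. They
therefore determine the Hodge numbers of $K_{a,b}(N)$ for all $a$, $b$ and $N$.

\begin{theorem}\label{exact}
Let $f\in M_k(W^{G_2})$.
\begin{enumerate}
\item The form $f$ is congruent modulo cusp forms to an element of
$F^pK_{a,b}(N)$ if and only if \eqref{difference} has an $H$-invariant solution
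$P$.
\item If $f$ is a cusp form, then $\gamma(\omega_f)=0$ if and only if
$\Lambda f=\frac{p(q+1)}{12}f$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{extend}
If \eqref{difference} has an $H$-invariant solution, then $R_f$ extends to a
section $\phi$ of $\CE(D)$ over $\Delta\cup D$.
\end{lemma}

\begin{proof}
The solution defines a section of $\CE$ over the triple points. A rational
function on $\PP^1$, with prescribed simple polar parts in $\C^\times$ and
prescribed values at $0$ and $\infty$, exists as soon as these data satisfy the
residue theorem, and it is then unique. On a double curve, this condition is
\eqref{difference}. We thus obtain $\phi$ on the double curves.

It remains to extend $\phi$ over each component of $\Delta$, for example
$\pi:\Delta_0\to X(N)$. The obstruction lies in $H^1(\Delta_0,\CE(-\pi^*C))$,
where $C$ is the divisor of cusps. Let $\lambda$ be the Hodge line bundle on
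$X(N)$. The degree in $y$ filters $\CE|_{\Delta_0}$, with quotients
$\pi^*\lambda^{p+1-i}$ for $0\le i\le j$. By \eqref{u}, the restriction of
$\CE$ to any fibre, smooth or not, is the $j$th symmetric power of the
non-split extension of $\CO$ by $\CO$. The connecting maps from $\pi_*$ of each
quotient to $R^1\pi_*$ of the preceding one are therefore isomorphisms. Since
$R^1\pi_*\CO=\lambda^{-1}$, we obtain $\pi_*\CE=\lambda^{p+1}$ and
$R^1\pi_*\CE=\lambda^{-q}$. As $p+1>2$ and $q\ge0$, both
$H^1(X(N),\lambda^{p+1}(-C))$ and $H^0(X(N),\lambda^{-q}(-C))$ vanish. Hence so
does the obstruction group.
\end{proof}

Abbreviate $H^3(\CA_2[N],\VV_{a,b})$ to $H^3$, and let $H^3_!$ be the image of
$H^3_c$ in it. The map $H^3_c\to H^3$ factors through the intersection
cohomology $IH^3$ of the Satake compactification. The group $IH^1$ injects into
$H^1(\CA_2[N],\VV_{a,b})$, which vanishes \cite[\S16]{BMS}. Thus $IH^3$ is
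primitive, and it is polarized by the intersection pairing \cite{Saito}. The
pairing is then non-degenerate on the image of $H^3_c$ in $IH^3$, so this image
maps isomorphically to $H^3_!$. In particular, $H^3_!$ is pure of weight
$p+q+1$, and the cup product defines a Hermitian norm on its part of type
$(p,q+1)$.

\begin{proof}[Proof of Theorem \ref{exact}]
Necessity is Lemma~\ref{corner} and Proposition~\ref{cusp}. Suppose that
\eqref{difference} has an $H$-invariant solution; for a cusp form, take $P=0$.
Let $\phi$ be as in Lemma~\ref{extend}. Its coboundary
$\delta\in H^1(X,\CE(-\Delta))$ maps to the coboundary of $R_f$ in
$H^1(X,\CE)$. By \eqref{FC} and Proposition~\ref{polar}, a constant multiple of
$\delta$ lifts to a class $\zeta\in F^pH^3_c$ whose image in $H^3$ is congruent
to $\gamma(\omega_f)$ modulo $F^{p+1}$.

Since $p+q+1<2p$, the class of $\gamma(\omega_f)$ in the graded piece of weight
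$2p$ lies in $F^{p+1}$. It also has type $(p,p)$, so it is zero. Part (1) now
follows from the strictness of $\gamma$.

Let $f$ be a cusp form. Then $\gamma(\omega_f)$ is the component of type
$(p,q+1)$ of the image of $\zeta$, so it lies in $H^3_!$. We claim that
\begin{equation}\label{norm}
\|\gamma(\omega_f)\|^2
=\kappa\,\Bigl\langle\frac{p(q+1)}{12}f-\Lambda f,\,f\Bigr\rangle,
\end{equation}
where the bracket is the Petersson product, and the constant $\kappa$ depends
only on $a$, $b$ and $N$. This will prove (2).

Up to a constant, the left-hand side is the pairing of $\zeta$ with
$\gamma(\overline{\omega_f})$. By the projection formula, this is the pairing
on $\cD[N]$ of the restriction of $\zeta$ with $\overline{\omega_f}$. As
$\overline{\omega_f}\in F^q$ and $p+q=a+b+2$, it depends only on the class of
$\zeta$ in $\gr_F^p$, that is, on $\delta$.

Extend $\phi$ locally to holomorphic sections of $\CE(D)$, and patch these by a
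partition of unity to a $C^\infty$ section $\Phi$. Then $\bar\partial\Phi$ is a
smooth form with values in $\CE(-\Delta)$ which represents $\delta$.
Lemmas~\ref{elliptic} and~\ref{diagonal} apply, so \eqref{limit} holds for the
associated function $\Psi$.

The two terms of $\overline{\omega_f}$ are exchanged by $\sw$, and contribute
equally. The first lies in the summand $S^{a-b}(-b)$ of \eqref{branch}. To pair
$\delta$ with it, we apply the composite
$$
\CE|_D\to\Omega_D^2(\log\Delta)\otimes\gr_F^a\CV_{a,b}
\to\lambda^k\boxtimes\lambda^2 ,
$$
in which the second map is projection to this summand. By the K\"unneth
formula, we then integrate over $\tau_2$ and take the Petersson product with
$f$. The composite is induced by a map of representations of the diagonal
torus, and the coefficient of $y^i$ in $\CE|_D$ has weights
$(p+1-i,\,1-q+i)$. It is therefore a constant times the coefficient of
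$y^{q+1}$. Since $f$ takes values in $W^{G_2}$, we may also apply $\Pi_{G_2}$,
and the form to be integrated becomes $\bar\partial\Psi\wedge d\tau_2$. By
Lemma~\ref{diagonal} and Stokes's theorem, its integral over the modular curve
in $\tau_2$ is a constant times $\Psi(\tau_1,i\infty)$. Now \eqref{limit} gives
\eqref{norm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}\,(2)]
Replacing $N$ by a multiple, we may assume that there is a non-zero elliptic
cusp form of weight $k$ and level $N$. Under $G_1$, both $W^{G_2}$ and $W^U$ are
multiples of the regular representation of $\SL(2,\Z/N)$. The second is
smaller, because the image of $U$ modulo $N$ has order $N^3>|\SL(2,\Z/N)|$.
Hence $\ker\Lambda$ contains a regular representation, and there is a cusp form
$f_0\ne0$ with $\Lambda f_0=0$.

Apply \eqref{norm} to the local system $\VV_{a-b,0}$, for which the space of
cusp forms and the operator $\Lambda$ are the same, and $p(q+1)$ is replaced by
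$k$. Proposition~\ref{cusp} shows that $\gamma(\omega_{f_0})\ne0$, so
$\kappa>0$. It follows that every eigenvalue of $\Lambda$ on cusp forms of
weight $k$ is at most $k/12$.

If $b>0$, then $(a+2)(b+1)>k$. By Proposition~\ref{cusp}, $F^pK_{a,b}(N)$
contains no non-zero cusp form, so $K_{a,b}(N)$ is of type $(p,p)$.
\end{proof}

\subsection*{Examples}
Let $\ell$ be a prime, and write $\mathbb F_\ell^4=V_1\oplus V_2$, where $G_i$
acts on $V_i$. Call a Lagrangian plane split if it has the form
$l_1\oplus l_2$, with $l_i\subset V_i$. Let $\varphi$ be a function on
$\PP(V_1)$ with sum zero, that is, a vector in the Steinberg representation of
$G_1$. Define a $G_2$-invariant function $\tilde\varphi$ on Lagrangians, which
is $\varphi(l_1)$ on $l_1\oplus l_2$ and vanishes on those which are not split.

For each $l_1$, there are two $U$-orbits of Lagrangians. One is a single split
Lagrangian, and the other has $\ell^2$ elements, of which $\ell$ are split. On
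these orbits, $\Pi_U\tilde\varphi$ takes the values $\varphi(l_1)$ and
$\varphi(l_1)/\ell$. The Lagrangians which are not split form a single
$G_2$-orbit, on which $\Pi_U\tilde\varphi$ has sum zero. It follows that
$$
\Lambda\tilde\varphi=\frac2{\ell+1}\,\tilde\varphi .
$$

If $M$ is squarefree, a newform of weight $k$ on $\Gamma_0(M)$ gives a cusp
form with values in the tensor product of the Steinberg representations at the
primes dividing $M$. By Theorem~\ref{exact}, the corresponding class lies in
$K_{k-2,0}(M)\otimes\C$ if $k=12\prod_{\ell\mid M}2/(\ell+1)$. This applies to
the newforms $\prod_{d\mid M}\eta(d\tau)^{24/\sigma_1(M)}$, where
$\sigma_1(M)=\sum_{d\mid M}d$, for
$$
(M,k)=(1,12),\ (2,8),\ (3,6),\ (5,4),\ (6,4),\ (11,2),\ (14,2),\ (15,2).
$$
The first of these is the exceptional case of Theorem~\ref{main}. The last
three show that $H^1(X_0(M))(-1)$ is a subquotient of $H^2(\CM_2[M],\Q)$ for
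$M=11$, $14$ and $15$.

\end{document}
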